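\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}}
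\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}

\title[Cohen--Macaulay sheaves on the Emerton--Gee stack]{Cohen--Macaulay Sheaves on the Emerton--Gee Stack Attached to Algebraic Representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ and every $p>n$ we construct, by purely local means, an exact functor from generic algebraic representations of $\GL_n$ over $\Zp$ to coherent sheaves on the Emerton--Gee stack of $\Qp$. As the categorical $p$-adic Langlands conjecture predicts, a lattice of highest weight $\lambda$ goes to a maximal Cohen--Macaulay sheaf of rank one on the crystalline stack of weight $\lambda+\rho$, and every $(2n-3)$-deep Serre weight goes to a locally self-dual Cohen--Macaulay sheaf. The functor is invariant under Frobenius twist of the fundamental representations. This categorifies the crystalline Breuil--M\'ezard identities for generic Hodge--Tate weights of size up to about $p^2/3n$. The sheaves are built by Hecke modifications on a local model for the moduli stack of Wach modules.
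\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with the notation needed to state the results. Fix an integer $n\geq2$ and a prime $p>n$. Let $G=\GL_n$ over $\Zp$, with standard representation $V$, and put $\rho=(n-1,\dots,1,0)$ and $d_0=n(n-1)/2$. Let $\Rep G$ be the category of algebraic representations on finitely generated $\Zp$-modules. A dominant weight $\lambda$ has a Weyl module $\Delta(\lambda)$ and a dual Weyl module $\nabla(\lambda)$ over $\Zp$, and a simple module $L(\lambda)$ over $\Fp$. If $W$ is free over $\Zp$ or killed by $p$, then $W^\circ$ is its contravariant dual (the dual, with $G$ acting through the transpose). In the second case $W^{(1)}$ is its Frobenius twist.

Let $\cX$ be the Emerton--Gee stack of rank $n$ \'etale $(\varphi,\Gamma)$-modules for $\Qp$ \cite{EG}. Let $\cX^\mu\subset\cX$ be the crystalline substack with Hodge--Tate weights $\mu$, where the cyclotomic character has weight $1$.

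\subsection{Context: Sheaves in the categorical $p$-adic Langlands program}

\subsubsection{The expected sheaves}
Emerton, Gee and Hellmann \cite[\S6.1]{EGH} conjecture that smooth representations of $\GL_n(\Qp)$ embed into coherent complexes on $\cX$. Composed with compact induction from $\GL_n(\Zp)$, their functor should be exact. It should send a lattice in $\nabla(\lambda)[1/p]$ to a Cohen--Macaulay sheaf of rank one on $\cX^{\lambda+\rho}$. The compact inductions of Serre weights generate the source category, so the sheaves attached to Serre weights are the basic objects of the conjecture. Their cycles should be those of the geometric Breuil--M\'ezard conjecture \cite[Conjecture 8.2.2]{EG}.

For $n=2$ the functor is constructed in \cite{DEG} from Colmez's correspondence. For general $n$ the usual substitute is Taylor--Wiles patching \cite{CEG}. It produces modules over one deformation ring at a time, with extra variables, and it depends on global choices. To our knowledge there has been no local construction of such an exact functor in arbitrary rank.

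\subsubsection{What local models have given}
Le, Le Hung, Levin and Morra \cite{LLHLM} study potentially crystalline stacks by placing them in a moduli stack of Breuil--Kisin modules and comparing the latter with an affine Grassmannian. Hjelle \cite{Hje} established this comparison for tame reductive groups, with the categorical conjecture as motivation, and his paper is the starting point of ours. So far such methods have given spaces and cycles rather than sheaves. Breuil--M\'ezard cycles for generic tame types and small weights are constructed in \cite{LLHLM} and, using affine Springer fibers, by Feng and Le Hung \cite{FLH}. For crystalline representations in arbitrary rank, Bartlett \cite{Bar} and Pham and Yin \cite{PY} treat Hodge--Tate weights in an interval of length at most about $p$. See also \cite{BLL}.

\subsection{What is proved here?}

\begin{definition}
Let $\lambda$ be dominant, $\mu=\lambda+\rho$, and $e(\lambda)=\lfloor(\mu_1-\mu_n)/(p-1)\rfloor$. We say that $\lambda$ is \emph{$m$-deep} if no $\mu_i-\mu_j$ with $i\neq j$ is congruent modulo $p$ to an integer of absolute value $\leq m$. We say that $\lambda$ is \emph{generic} if it is $(2e(\lambda)-1)$-deep. An object of $\Rep G$ is $m$-deep, or generic, if the highest weights of all its simple subquotients are.
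\end{definition}

A $p$-restricted weight that is $(2n-3)$-deep is generic. If $\lambda$ is generic, so is every lattice in $\nabla(\lambda)[1/p]$, by the linkage principle. There are generic weights with $\mu_1-\mu_n$ as large as about $p^2/2n$.

By a coherent sheaf on $\cX$ we mean a $p$-adic system of coherent sheaves on algebraic closed substacks. For a representation $\bar r$ of $\mathrm{Gal}(\overline{\mathbb{Q}}_p/\Qp)$ over a finite field, let $R_{\bar r}$ be its framed deformation ring and $R^\mu_{\bar r}$ the crystalline quotient of weight $\mu$.

\begin{maintheorem}[Section \ref{sec:proofA}]\label{thmA}
There is a faithful exact $\Zp$-linear functor $\fA$ from the generic objects of $\Rep G$ to coherent sheaves on $\cX$, with the following properties. Write $M_{\bar r}(W)$ for the pullback of $\fA(W)$ to $R_{\bar r}$.
\begin{enumerate}
\item If $W\neq0$ is torsion, then $\fA(W)$ is Cohen--Macaulay of dimension $d_0=\dim\cX_{\mathrm{red}}$.
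\item If $pW=0$, then $M_{\bar r}(W^\circ)$ is isomorphic to the Cohen--Macaulay dual of $M_{\bar r}(W)$.
\item If $W$ is a lattice in $\nabla(\lambda)[1/p]$, then $M_{\bar r}(W)$ is a faithful maximal Cohen--Macaulay $R_{\bar r}^{\lambda+\rho}$-module, and $M_{\bar r}(W)[1/p]$ is locally free of rank one. In particular the scheme-theoretic support of $\fA(W)$ is $\cX^{\lambda+\rho}$.
\end{enumerate}
\end{maintheorem}

Modulo $p$, the conjectural functor depends only on the restriction of $W$ to $\GL_n(\Fp)$. On Grothendieck groups, this restriction amounts to identifying each fundamental representation with its Frobenius twist. Our functor makes the same identifications.

\begin{maintheorem}[Section \ref{sec:frob}]\label{thmB}
\leavevmode
\begin{enumerate}
\item Let $U=\bigwedge^aV\otimes\Fp$ with $1\leq a\leq n$. Let $W$ be $n$-deep and killed by $p$, with $W\otimes U$ and $W\otimes U^{(1)}$ generic. Then, naturally in $W$,
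\[\fA(W\otimes U^{(1)})\cong\fA(W\otimes U).\]
\item Let $\lambda$ be $(3e(\lambda)+n)$-deep. Every Serre weight $\sigma$ in $\nabla(\lambda)/p$ is the restriction of a generic $L(\lambda_\sigma)$ with $\lambda_\sigma$ $p$-restricted. The effective cycle $Z_\sigma$ of $\fA(L(\lambda_\sigma))$ depends only on $\sigma$, and
\[Z(\cX^{\lambda+\rho}_{\Fp})=\sum_\sigma[\nabla(\lambda)/p:\sigma]\,Z_\sigma .\]
\end{enumerate}
\end{maintheorem}

\subsection{The local model}
We use Wach modules in place of Breuil--Kisin modules. The monodromy condition is then exact and integral in every weight: a lattice must be stable under a twisted derivation $\Theta$. Our local model $\Sp$ is the resulting family of deformed affine Springer fibers. On it no genericity is needed.

\begin{maintheorem}[Theorem \ref{thm:M}]\label{thmC}
There is an exact functor $\cM$ from all of $\Rep G$ to equivariant coherent sheaves on $\Sp$. It sends lattices to maximal Cohen--Macaulay sheaves, contravariant duality to Grothendieck duality, and tensoring with $V$ to the minuscule Hecke modification.
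\end{maintheorem}

We start from a square root of the canonical bundle of the flag variety, placed in weight $\rho$, and apply the Hecke modification $k$ times. A vanishing theorem shows that the result is a Cohen--Macaulay sheaf. The symmetric group $S_k$ acts on it with a filtration by Specht lattices, and Schur--Weyl duality then defines $\cM$. Straightening, as in \cite{PR} and \cite{Hje}, carries $\cM$ to the stack of Wach modules. In generic weights the support is finite over $\cX$.

Several ingredients come from elsewhere. The braid functors are those of Bezrukavnikov and Riche \cite{BR}, who also point out their relation to Hodge modules. In characteristic $p$ we replace Hodge theory by Petrov's decomposition theorem \cite{Pet}. Modifications of $(\varphi,\Gamma)$-modules over the Robba ring were related to translation functors by Ding and by Wu, see \cite{Wu}. The action of $S_k$ imitates the degenerate affine Hecke algebra action on translation functors \cite{CR}. The combinatorics follows Knop and Sahi \cite{KS} and Murphy \cite{Mur}.

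\subsection{Future work}
We do not extend $\fA$ to representations of $\GL_n(\Qp)$, and we do not compare it with patched modules. Descending $\fA$ to all generic representations of $\GL_n(\Fp)$ would require a compatibility between the isomorphisms of Theorem \ref{thmB} which we have not proved. Removing genericity requires a vanishing theorem along the fibers of the map from Wach modules to $\cX$.

\section{Preliminaries}

\subsection{Rings}
Let $\varphi$ and $\Zp^\times$ act on $\Zp[[u]]$ by raising $1+u$ to the corresponding power. The invariants of the Teichm\"uller subgroup form the ring
\[\fS=\Zp[[v]],\qquad v=\sum_{a\in\Fp}(1+u)^{[a]}-p .\]
Put $x=v+p$. Then $\varphi(v)$ is a unit times $vx^{p-1}$. Let $\gamma$ be the action of $1+p$. We have $\gamma(v)\in v\fS$ and $\gamma(x)\equiv(1+p)x\bmod x^2$. Hence $\delta=(1-\gamma)/v$ maps $\fS$ into $x\fS$, and $\delta(x)\equiv x\bmod x^2$.

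All schemes and stacks are $p$-adic formal. Thus $p$ is nilpotent in a test ring $R$, and $R[[v]]=R[[x]]$ and $R((v))=R((x))$.

\begin{lemma}\label{lem:delta}
In $\Fp[[x]]$ we have $\delta(x^{p-1})\equiv-x^{p-1}+x^p\bmod x^{p+1}$.
\end{lemma}
\begin{proof}
Write $1+u=E(s)$, with $E$ the Artin--Hasse exponential, and put $w=s^{p-1}$. Then $\Fp[[x]]=\Fp[[w]]$. From $E(\gamma s)=E(s)E(s^p)$ and $E'/E=1+w+O(w^2)$ we get $\gamma(s)=s(1+w-w^2+O(w^3))$. Therefore $(\gamma-1)(1/w)=1-w+O(w^2)$. Since $\gamma(x)=x-x^2+\cdots$, we have $x=w+O(w^2)$, and so $(\gamma-1)(1/x)=1-x+O(x^2)$. Multiply by $x^p$, using $\gamma(x^p)=x^p+O(x^{2p})$ and $p\geq3$.
\end{proof}

\subsection{$\Theta$-modules}
A \emph{$\Theta$-module} over $R$ is a projective $R[[x]]$-module $N$ of rank $n$ with an $R$-linear operator satisfying $\Theta(fm)=\gamma(f)\Theta(m)+\delta(f)m$. Equivalently, $N$ has a semilinear automorphism $\gamma=1-v\Theta$ which is trivial modulo $v$. We call $N$ \emph{regular} if $\Theta N\subset xN$. The operator extends to $N[1/x]$, and a lattice in $N[1/x]$ is \emph{stable} if $\Theta$ preserves it.

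On $N/xN$ the operator $\Theta$ is linear, and we define the \emph{Sen operator}
\[C=\log(1+p\Theta)/\log(1+p).\]
We have $C\equiv\Theta\bmod p$, and each of $C$ and $\Theta$ is a restricted power series in the other. The Sen operator of $xN$ is $C+1$.

\subsection{Polynomial representations}\label{sec:rep}
Let $\mathrm{Pol}_k\subset\Rep G$ consist of the polynomial representations of degree $k$. For a partition $\lambda$ of $k$ with at most $n$ parts and transpose $\lambda'$, let $a_\lambda$ be the sign idempotent of the Young subgroup $S_{\lambda'}$. It lies in $\Zp S_k$ because $p>n$. We use the following standard facts \cite[Chapters II.A, II.B, II.E]{Jan}, \cite{Don}, \cite{dCP}.
\begin{enumerate}
\item[(R1)] $\mathrm{Pol}_k$ has finite global dimension, and its projectives have Weyl filtrations. The complex $\mathrm{RHom}(\Delta(\lambda),\nabla(\nu))$ is $\Zp$ if $\lambda=\nu$ and $0$ otherwise. The category $D^b(\mathrm{Pol}_k)$ is the bounded homotopy category of tilting modules.
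\item[(R2)] The tilting modules are the summands of sums of modules $a_\lambda V^{\otimes k}$, hence of sums of copies of $V^{\otimes k}$. The map $\Zp S_k\to\mathrm{End}_G(V^{\otimes k})$ is surjective.
\item[(R3)] $\Delta(\lambda)$ embeds in $a_\lambda V^{\otimes k}$ with Weyl filtered cokernel. So the Specht lattice $S^\lambda=\Hom_G(\Delta(\lambda),V^{\otimes k})$ is generated over $\Zp S_k$ by a vector fixed by $a_\lambda$.
\end{enumerate}

Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\mathbb{Z}^n$. A \emph{path} is a word $t=(t_1,\dots,t_k)$ in $1,\dots,n$ such that every $\mu^j=\rho+\epsilon_{t_1}+\dots+\epsilon_{t_j}$ is strictly decreasing. Its \emph{shape} is $\mu^k-\rho$. Paths are the same as standard tableaux. Put $c_j(t)=\mu^{j-1}_{t_j}$. In Young's seminormal form \cite{Ram}, $S^\lambda[1/p]$ is the space of functions on paths of shape $\lambda$, with
\begin{equation}\label{eq:young}
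(s_jf)(t)=\kappa^{-1}f(t)+(1-\kappa^{-1})f(s_jt),\qquad\kappa=c_{j+1}(t)-c_j(t).
\end{equation}
Here $f(s_jt)=0$ if $s_jt$ is not a path.

\section{The local model and its Hecke correspondences}

\subsection{The space $\Sp$}
Let $S$ be the affine space of regular operators $\Theta=\delta+B\gamma$ on $\Lambda=R[[x]]^n$, so that $B\in x\mathrm{Mat}_n(R[[x]])$. Let $\Gr$ be the affine Grassmannian of lattices in $\Lambda[1/x]$, and define
\[\Sp=\{(\Theta,N)\in S\times\Gr: N\text{ is stable}\}.\]
The positive loop group $L^+G$ acts on $\Sp$, and our sheaves and functors are equivariant. Each construction involves a bounded part of $\Gr$ and finitely many coefficients of $B$. We therefore truncate $B$ modulo a large power of $x$ without changing notation, and put $d=\dim S_{\Fp}+d_0$.

Let $\cB$ be the variety of flags $F_\bullet$ in $\Lambda/x\Lambda$, and let $\cO(-\rho)=\bigotimes_{i<n}\det F_i$. Ignoring equivariance, its square is the canonical bundle $K_\cB$.

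\subsubsection{The special fiber}\label{sec:special}
Let $\nu$ be weakly decreasing. A lattice has \emph{type} $\nu$ if it is spanned by the $x^{\nu_i}\beta_i$ for some basis $\beta$ of $\Lambda$. It is then stable if and only if $x^{\nu_i-\nu_j}$ divides $B_{ij}$ for $i<j$. So the locus $\Sp_\nu\subset\Sp_{\Fp}$ of type $\nu$ is an affine bundle over the Schubert cell $\Gr^\nu$, and
\[\dim\Sp_\nu=\dim S_{\Fp}+\#\{i<j:\nu_i>\nu_j\}\leq d .\]
In this basis $\Theta$ is upper triangular on $N/xN$, with diagonal $(\nu_1,\dots,\nu_n)$.

\subsubsection{The generic fiber}
The ring $\Qp[[x]]$ has a uniformizer $y$ with $\gamma(y)=(1+p)y$. After inverting $p$, the operator $\gamma$ is diagonalizable on $\Lambda/x^m\Lambda$, with eigenspaces $y^j\Lambda^{\gamma=1}$. Stable lattices are thus graded lattices, that is, filtrations of $\Lambda/x\Lambda$. So the generic fiber of $\Sp$ is a disjoint union of partial flag bundles over $S$, indexed by the type. For strictly decreasing $\mu$, let $\cK_\mu$ be the line bundle $\cO(-\rho)$ on the component of type $\mu$.

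\subsection{Chains and derived structures}
A \emph{chain} is a sequence of lattices $N_i\subset N_{i+1}$ with invertible quotients and $N_{i-n}=xN_i$. Let $\Sp_I\subset S\times\Fl$ be the space of stable chains, and let $\pi:\Sp_I\to\Sp$ send $N_\bullet$ to $N_n$. Let $c_i$ be the eigenvalue of $C$ on $N_i/N_{i-1}$, so that $c_{i-n}=c_i+1$.

Consider the stack of $\Theta$-modules with a stable partial chain of a given kind. It is the quotient of an affine space by a parahoric group, with reductive quotient $L$. The Sen operator on the graded pieces gives a flat map from this stack to $[\mathfrak l/L]$. Refining the chain is the base change of a partial Grothendieck--Springer map $[\mathfrak q/Q]\to[\mathfrak l/L]$.

We give $\Sp$, $\Sp_I$ and their partial variants the derived structure which they have as fibers of these stacks over $\Lambda[1/x]$. Every forgetful map between them is then a derived base change of a Grothendieck--Springer map. Consequently, identities between kernels over $[\mathfrak l/L]$ give identities between functors. Until Section \ref{sec:wach}, functors are derived and filtrations of complexes are successive cones. All our complexes are direct images from bounded parts. A complex concentrated in degree $0$ is simply a sheaf on the underlying classical space.

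Let $\DD$ be Grothendieck duality over $\Zp$ on $S\times\Gr$ or $S\times\Fl$, shifted by $d$. We call a sheaf on $\Sp$ \emph{MCM} if it is $\Zp$-flat and its reduction is Cohen--Macaulay of dimension $d$. The shift is chosen so that $\DD$ preserves MCM sheaves.

\begin{lemma}\label{lem:CM}
If a bounded coherent complex $\cF$ on $\Sp$ and its dual $\DD\cF$ both lie in degrees $\leq0$, then $\cF$ is an MCM sheaf. The analogous statement holds over $\Fp$.
\end{lemma}
\begin{proof}
Reduce modulo $p$. Supports have dimension $\leq d$, so the dual of a complex in degrees $\leq0$ lies in degrees $\geq0$. Hence the reduction and its dual are both sheaves.
\end{proof}

\subsection{Correspondences}
Let $\omega$ be the automorphism $(\omega N)_i=N_{i-1}$ of $\Sp_I$. For $i\in\mathbb{Z}/n$, consider chains $N_\bullet$ and $N'_\bullet$ which agree away from the index $i$. They give lines $F$ and $F'$ in $Q=N_{i+1}/N_{i-1}$. Let $Z_i$ be the derived zero locus of
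\[C-c_i:Q/F\to Q/F'\]
in the $\mathbb{P}^1$-bundle over $\Sp_I$ parametrizing $F'$. On $Z_i$ the chain $N'_\bullet$ is stable, with $c_i$ and $c_{i+1}$ exchanged. The locus is unchanged if we use $\Theta$ in place of $C$. Let $T_i$ be pullback followed by pushforward along $Z_i$. Where $c_i-c_{i+1}$ is a unit, $Z_i$ is the graph of an isomorphism.

Let $\Sp_P$ be the space of stable pairs $N\supset N'$ of colength one. Factor $\pi=\pi_P\pi'$, where $\pi'(N_\bullet)=(N_n,N_{n-1})$ and $\pi_P(N,N')=N$. Let $c$ be the eigenvalue of $C$ on $N/N'$. The \emph{Hecke functor} $H$ is $\pi_P^*$ followed by pushforward along $(N,N')\mapsto N'$.

\begin{lemma}\label{lem:kernels}
\leavevmode
\begin{enumerate}
\item The $T_i$ satisfy the braid relations. Moreover $\omega T_i=T_{i+1}\omega$, and $\pi_*T_i\cong\pi_*$ for $1\leq i<n$.
\item The functor $\pi_P^*\pi_*$ has a filtration $\Fil^n\to\dots\to\Fil^1=\pi_P^*\pi_*$ with $\mathrm{gr}^i\cong\pi'_*T_{n-1}\cdots T_i$. The map $\Fil^{i+1}\to\Fil^i$ is multiplication by $c-c_i$.
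\end{enumerate}
Where the eigenvalues involved are distinct, these isomorphisms are the tautological ones. Part (2) also holds for any block of consecutive steps of the chain in place of $N_n/N_0$.
\end{lemma}
\begin{proof}
(1) The relation with $\omega$ is clear. The equation of $Z_i$ is a section of a line bundle of degree $1$ on the fibers, so $\cO_{Z_i}$ pushes forward to $\cO$. This gives $\pi_*T_i\cong\pi_*$.

The braid relations are proved over $\mathbb{Z}$ in \cite[\S\S1.3, 1.5]{BR}. We recall the case of $\GL_3$ in the form we need. Over $\mathfrak b$, the correspondence for $T_1T_2T_1$ is the zero locus $Z$ of a section of a rank $3$ bundle on the product of $\mathfrak b$ with the Bott--Samelson threefold. A stationary step forces two eigenvalues to agree, and a moving step forces the new flag to be stable. Counting these linear conditions, the part of $Z$ over the boundary has dimension $5$ in each characteristic, while the rest is smooth and irreducible of dimension $6$. So $Z$ is an integral complete intersection. The nontrivial fibers of the Bott--Samelson map are lines, on which the dual bundle is an extension of $\cO(-1)$, $\cO$ and $\cO(1)$. Hence $R^1$ vanishes for $\cO_Z$ and for its ideal. The kernel is therefore the structure sheaf of the image, which is the closure of the graph of the longest element. The same holds for $T_2T_1T_2$.

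(2) Let $F_\bullet$ be the flag in $\bar N=N/xN$, and let $\xi=(\xi_1,\dots,\xi_n)$ be the equation of $N'$ in an adapted basis. Let $Y_i$ be the derived locus $\xi C=c\xi$ in the projective space $\{\xi_1=\dots=\xi_{i-1}=0\}$. The kernel of $\pi_P^*\pi_*$ is $\cO_{Y_1}$. Since $C$ is triangular, the first equation of $Y_i$ is $\xi_i(c-c_i)=0$. This gives a triangle
\[\cO_{Y_{i+1}}\xrightarrow{c-c_i}\cO_{Y_i}\to\cO_{Y_i'},\]
where $Y_i'$ is the zero locus of $\xi(C-c_i):\bar N/F_i\to N/N'$.

Now $Y_n'$ is the graph of $\pi'$, so it suffices to show that $Z_i$ followed by $Y'_{i+1}$ has kernel $\cO_{Y'_i}$. This composite lies in the space of pairs $(\xi,F_i')$ with $\xi(F_i')=0$, which is the blow-up of $\{\xi_i=\xi_{i+1}=0\}$. Its equations are those of the pullback of $Y_i'$, except that the equation on $F_{i+1}/F_i$ is divided by the equation of the exceptional divisor. The two Koszul complexes thus differ by a complex on the exceptional divisor whose terms have degree $-1$ on its fibers. That complex has direct image zero.
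\end{proof}

\section{Vanishing and the Pieri filtration}

\subsection{Standard complexes}
The extended affine Weyl group acts on $\mathbb{Z}^n$ as $\omega$ and the $Z_i$ act on eigenvalues. Thus $\omega\nu=(\nu_n+1,\nu_1,\dots,\nu_{n-1})$, and $s_i$ exchanges $\nu_i$ and $\nu_{i+1}$, where $\nu_{i-n}=\nu_i+1$. Let $y_\nu$ be the shortest element taking $0$ to $\nu$. Its length is the number of pairs $i<j$ with $\nu_i<\nu_j$, modulo translation by $n$.

Let $\cG_0$ be the line bundle $\cO(-\rho)$ on $S\times\cB\subset\Sp_I$. For a reduced expression $y_\nu=\omega^ks_{i_\ell}\cdots s_{i_1}$ put
\[\cG_\nu=\omega^kT_{i_\ell}\cdots T_{i_1}\cG_0,\qquad\cC_\nu=\pi_*\cG_\nu .\]
So $\cG_\nu$ is the direct image of $\cO(-\rho)$ from an iterated fiber product of the $Z_{i_j}$, which we call the \emph{tower}. Each step exchanges two distinct integers, so the generic fiber of the tower is that of $S\times\cB$. By Lemma \ref{lem:kernels}, $\cG_\nu$ is independent of the reduced expression, compatibly with this identification.

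\begin{lemma}\label{lem:recursion}
We have $\omega\cG_\nu=\cG_{\omega\nu}$, and $T_i\cG_\nu=\cG_{s_i\nu}$ if $\nu_i>\nu_{i+1}$. The complex $\cC_\nu$ is unchanged by permuting $\nu$, and it vanishes if $\nu$ has a repeated entry.
\end{lemma}
\begin{proof}
The first two claims follow from the length formula, and the third from $\pi_*T_i\cong\pi_*$. For $1\leq j<n$, the bundle $\cO(-\rho)$ has degree $-1$ on the lines obtained by varying $F_j$. So Lemma \ref{lem:kernels}(2) for a block of size two gives $T_j\cG_0=\cG_0[1]$. If $\nu_i=\nu_{i+1}$, then $s_iy_\nu=y_\nu s_j$ for such a $j$, and lengths add. Hence $\cC_\nu\cong\pi_*T_i\cG_\nu\cong\cC_\nu[1]$, and this bounded complex is zero.
\end{proof}

For $\nu=\rho$ the integers exchanged differ by less than $p$. The tower is therefore $S\times\cB$ itself, and $\DD\cC_\rho\cong\cC_\rho$.

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:vanishing}
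For every $\nu$, the complexes $\cG_\nu$ and $\DD\cG_\nu$ lie in degrees $\leq0$.
\end{theorem}
\begin{proof}
We may ignore the automorphism $\omega^k$. Let $\Sigma$ be the smooth projective scheme of galleries of chains $(N^{(0)}_\bullet,\dots,N^{(\ell)}_\bullet)$ of kind $(i_1,\dots,i_\ell)$ with $N^{(0)}_n=\Lambda$. Let $\tau:\Sigma\to\Fl$ give the last chain. At step $j$ we have lines $F_j,F'_j\subset Q_j$. Let $\partial_j$ be the divisor $F_j=F_j'$, and let $\partial=\sum\partial_j$.

\emph{Step 1: a Koszul complex.} Let $\mathfrak i_j$ be the module of $\gamma$-semilinear maps preserving $N^{(j)}_\bullet$. The operators $\Theta$ preserving this chain form a torsor under $\mathfrak i_j$. Let $\mathfrak a_j\subset\mathfrak i_{j-1}\cap\mathfrak i_j$ consist of the maps which act on $Q_j$ as a scalar plus an element of $\Hom(Q_j/F_j,F_j')$. The condition defining $Z_{i_j}$ cuts out a torsor under $\mathfrak a_j$, and $\mathfrak i_{j-1}/\mathfrak a_j=\Hom(Q_j/F_j,Q_j/F_j')$.

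The tower is the derived fiber product of $S$ and these torsors over the torsors under $\mathfrak i_0,\dots,\mathfrak i_{\ell-1}$. It is therefore the derived zero locus in $S\times\Sigma$ of a section of
\[\cE=\mathrm{coker}\Big(\bigoplus_{j=1}^\ell\mathfrak a_j\to\bigoplus_{j=0}^{\ell-1}\mathfrak i_j\Big).\]
The difference map here is triangular, so $\cE$ is a vector bundle on $\Sigma$ with graded pieces $\mathfrak i_{j-1}/\mathfrak a_j$. In particular
\begin{equation}\label{eq:det}
\det\cE=\bigotimes_jF_j\otimes F_j'^{-1}=K_{\Sigma/\cB}^{-1}(-\partial).
\end{equation}
Thus $\cG_\nu$ is the direct image of the Koszul complex twisted by $\cO(-\rho)$. By \eqref{eq:det}, $\DD\cG_\nu$ is the direct image of the same complex twisted further by $\cO(-\partial)$. By Nakayama's lemma it suffices to prove over $\Fp$ that
\begin{equation}\label{eq:van}
R^i\tau_*\big(\textstyle\bigwedge^b\cE^\vee\otimes\cO(-\rho)(-\eta\partial)\big)=0\qquad\text{for }i>b\text{ and }\eta\in\{0,1\}.
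\end{equation}

\emph{Step 2: degeneration of $\gamma$.} Replace $\gamma$ by $\gamma_t(x)=t^{-1}\gamma(tx)$. This spreads $\cE$ out over $\Sigma\times\mathbb{A}^1$, equivariantly for loop rotation, and $\gamma_0$ is the identity. The locus where \eqref{eq:van} fails is closed, proper over $\mathbb{A}^1$ and $\mathbb{G}_m$-stable. If \eqref{eq:van} holds at $t=0$, this locus misses the fiber at $0$ and so is empty. We may therefore assume that $\gamma=1$.

All our bundles now live on the stack of galleries without framing. By flat base change we may fix the last chain instead of $N^{(0)}_n$. This replaces $\tau$ by $\tau':\Sigma'\to\Gr$, where $\Sigma'$ is a Bott--Samelson variety of dimension $\ell$ and $\tau'$ gives $N^{(0)}_n$.

\emph{Step 3: $\cE\cong\Omega^1_{\Sigma'}(\log\partial)$.} Use the pairing $\mathrm{Res}\,\mathrm{tr}(XY)\,dx/x$ on the loop algebra. A section of $\cE^\vee$ is a sequence $(X_j\bmod\mathfrak i_j^\perp)$ with $X_\ell=0$ and $X_{j-1}-X_j\in\mathfrak a_j^\perp$. A tangent vector to $\Sigma'$ is a sequence $(X_j\bmod\mathfrak i_j)$ with $X_\ell=0$ and $X_{j-1}-X_j\in\mathfrak p_j$, where $\mathfrak p_j$ is the parahoric algebra of step $j$.

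The module $\mathfrak a_j^\perp$ is the extension of $\{X\in\mathfrak{sl}(Q_j):XF'_j\subset F_j\}$ by the pronilpotent radical of $\mathfrak p_j$. So there is a natural map $\cE^\vee\to T_{\Sigma'}$. Along $\partial_j$ we have $\mathfrak a_j^\perp\subset\mathfrak i_j$, so the map lands in $T_{\Sigma'}(-\log\partial)$. It is triangular, with diagonal entries $\mathfrak a_j^\perp/\mathfrak i_{j-1}^\perp\to\mathfrak p_j/\mathfrak i_{j-1}$. If $F_j=\langle(1,0)\rangle$ and $F'_j=\langle(1,z)\rangle$, the source is generated by $\left(\begin{smallmatrix}1&0\\z&-1\end{smallmatrix}\right)$, whose image is $z$. The determinant thus has divisor $\partial$, which proves the claim.

\emph{Step 4: conclusion.} By \eqref{eq:det}, $\det\cE^\vee$ is the product over $1\leq i\leq n$ of the Pl\"ucker line bundles of the $N_i^{(0)}$. This has two consequences. First, $\det\cE^\vee\otimes\cO(-\rho)$ is pulled back along $\tau'$. So \eqref{eq:van} says that
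\[R^i\tau'_*\,\Omega^a_{\Sigma'}(\log\partial)(-\eta\partial)=0\qquad\text{for }a+i>\ell .\]
Second, $K_{\Sigma'}(\partial)^{-1}$ is globally generated. Choose a section which is nonzero at the point $\bigcap\partial_j$. Its $(p-1)$-st power gives a Frobenius splitting \cite[Proposition 1.3.11]{BK}.

Since $\Sigma'\setminus\partial$ is an affine space, some ample divisor $A$ is supported on $\partial$. Since $y_\nu$ is minimal in its coset, $\Sigma'\setminus\partial$ is the preimage of the open Schubert cell in the image of $\tau'$. So the extremal Pl\"ucker coordinate defines an effective divisor $A_0$, pulled back along $\tau'$, whose support is exactly $\partial$. For $m\gg0$ the $\tau'$-ample divisors $A\pm mA_0$ have all coefficients of sign $\pm$. Lemma \ref{lem:nakano} now gives the vanishing.
\end{proof}

\begin{proposition}\label{prop:C}
Let $\mu$ be strictly decreasing.
\begin{enumerate}
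\item $\cC_\mu$ is an MCM sheaf with $\cC_\mu[1/p]=\cK_\mu$.
\item At each point of the support of $\cC_\mu/p$, the lattice $N$ has type $\leq\mu$, and $\Theta$ has eigenvalues $\mu_1,\dots,\mu_n$ on $N/xN$. Over $\Gr^\mu$, the sheaf $\cC_\mu/p$ is a line bundle on $\Sp_\mu$.
\item We have $H\cC_\mu[1/p]=\bigoplus_i\cK_{\mu+\epsilon_i}$, summed over those $i$ with $\mu+\epsilon_i$ strictly decreasing. The complex $H\cC_\mu$ has a filtration with graded pieces $\cC_{\mu+\epsilon_i}$. The step $\Fil^i$ has no components of index $<i$, and its image in $\cK_{\mu+\epsilon_i}$ is $\prod_{j<i}(\mu_i-\mu_j)\cdot\cC_{\mu+\epsilon_i}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Apply Lemma \ref{lem:kernels}(2) to blocks of size $n,n-1,\dots,2$. With Lemma \ref{lem:recursion}, this filters $\pi^*\cC_\mu$ by the $\cG_\nu$ with $\nu$ a permutation of $\mu$. So $\pi^*\cC_\mu$ and its dual lie in degrees $\leq0$. Locally the matrix of $C$ lifts to $S\times\Gr$, so $\pi$ extends to a base change of $\tilde{\mathfrak g}\to\mathfrak g$ over the ambient space. That map is surjective and has trivial dualizing complex. Hence $\pi^*$ commutes with $\DD$ and detects the top nonzero degree. Now apply Lemma \ref{lem:CM}.

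(2) The first claim can be read off from the tower. The map $\Sigma\to\Gr$ is an isomorphism over $\Gr^\mu$, because $y_\mu$ is minimal in its double coset and $\mu$ is regular. Over a point of $\Gr^\mu$ the tower is cut out of $S$ by $\ell$ affine linear equations. It is nonempty, as one sees from $\Theta=\delta$ and equivariance. It lies in the fiber of $\Sp_\mu$, which has codimension $\sum_{i<j}(\mu_i-\mu_j-1)=\ell$. So the two agree.

(3) By Lemmas \ref{lem:kernels}(2) and \ref{lem:recursion}, the $i$-th graded piece is
\[\pi_*\omega T_{n-1}\cdots T_i\cG_\mu=\cC_{(\mu_i+1,\mu_1,\dots,\widehat{\mu_i},\dots,\mu_n)}=\cC_{\mu+\epsilon_i}.\]
On the generic fiber $c_j=\mu_j$, and the $i$-th summand comes from the sheet $c=\mu_i$. The step $\Fil^i$ is embedded by $\prod_{j<i}(c-c_j)$.
\end{proof}

\section{The functor on the local model}

Put $\cM_k=H^k\cC_\rho$. By Proposition \ref{prop:C} this is an MCM sheaf. A section $f$ of $\cM_k[1/p]$ has a component $f(t)\in\cK_{\lambda+\rho}$ for each path $t$ of length $k$, where $\lambda$ is the shape of $t$. Order words lexicographically, and let $\Fil^t\subset\cM_k$ consist of the sections which vanish on all paths $<t$. Iterating Proposition \ref{prop:C}(3) gives
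\begin{equation}\label{eq:alpha}
\{f(t):f\in\Fil^t\}=\alpha_t\,\cC_{\lambda+\rho},\qquad\alpha_t=\prod_{j=1}^k\prod_{i<t_j}\big(c_j(t)-\mu^{j-1}_i\big).
\end{equation}

\subsection{The action of the symmetric group}
The functor $H^2$ is given by the space $Y$ of stable triples $N\supset N'\supset N''$. Let $c_1$ and $c_2$ be the eigenvalues on $N/N'$ and $N'/N''$, and let $Y^0$ be the locus $xN\subset N''$.

Seen from $N'$, the space $Y$ parametrizes a line $\langle l\rangle=xN/xN'$ and a hyperplane $\ker\xi=N''/xN'$ in $N'/xN'$. The equations are $Cl=(c_1+1)l$ and $\xi C=c_2\xi$. Given the first, the $l$-component of the second reads $\xi(l)(c_1+1-c_2)=0$. Replacing it by $\xi(l)=0$ defines $Y^0$. So multiplication by $c_1+1-c_2$ is a map $\cO_{Y^0}\to\cO_Y$.

The map $Y^0\to\{N\supset N''\supset xN\}$ is a base change of $\widetilde{\mathfrak{gl}}_2\to\mathfrak{gl}_2$. The direct image of $\cO_{Y^0}$ is thus free on $1$ and $c_1$, and it carries the divided difference $\vartheta(f)=(f(c_1,c_2)-f(c_2,c_1))/(c_1-c_2)$. Define an endomorphism $s$ of $H^2$ by
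\[1-s=(c_1+1-c_2)\circ\vartheta\circ(\text{restriction to }Y^0).\]
Let $s_j$ be the resulting endomorphism of $H^k$ at steps $j$ and $j+1$.

\begin{lemma}\label{lem:Sk}
The $s_j$ define an action of $\mathrm{End}_G(V^{\otimes k})$ on $\cM_k$. There is an isomorphism $\cM_k\cong\DD\cM_k$ for which they are self-adjoint.
\end{lemma}
\begin{proof}
On the generic fiber, $Y^0$ is the locus $t_j\neq t_{j+1}$, and the two sheets over $(N,N'')$ are $t$ and $s_jt$. A sheet passing through a weight with a repeated entry contributes zero. Hence
\[((1-s_j)f)(t)=(1-\kappa^{-1})\big(f(t)-f(s_jt)\big).\]
This also holds if $t_j=t_{j+1}$, since then $\kappa=1$ and both sides vanish. It is formula \eqref{eq:young}, so $\cM_k[1/p]=\bigoplus_\lambda S^\lambda\otimes\cK_{\lambda+\rho}$, where $\lambda$ has at most $n$ parts. As $\cM_k$ is $\Zp$-flat, the first claim follows from (R2).

The map $\pi_P$ is the zero locus of a vector field on a projective bundle. Its dualizing complex is therefore trivial, and on the \'etale locus its trace has weight $\prod_{i'\neq i}(c_i-c_{i'})^{-1}$ on the $i$-th sheet. So the self-duality of $\cC_\rho$ induces one of $\cM_k$, which is diagonal on paths with weights
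\[g_t=\prod_j\prod_{i\neq t_j}\big(c_j(t)-\mu_i^{j-1}\big)^{-1}.\]
If $t\neq s_jt$ are both paths, then $(\kappa-1)g_t=(\kappa+1)g_{s_jt}$. This says that \eqref{eq:young} is self-adjoint.
\end{proof}

\subsection{The Specht filtration}
Choose a total order on partitions refining dominance. Let $\cM_k^{\leq\lambda}$ consist of the sections which vanish on all paths of shape $>\lambda$.

\begin{proposition}\label{prop:specht}
There is an $S_k$-equivariant isomorphism $\cM_k^{\leq\lambda}/\cM_k^{<\lambda}\cong S^\lambda\otimes_{\Zp}\cC_{\lambda+\rho}$.
\end{proposition}
\begin{proof}
Cut $\{1,\dots,k\}$ into consecutive blocks of lengths $\lambda_1',\lambda_2',\dots$, and consider the path $t_\lambda=(1,\dots,\lambda_1',1,\dots,\lambda_2',\dots)$. Every path $t$ of shape $\lambda$ is $w_tt_\lambda$, where the shuffle $w_t$ takes the $m$-th block to the $m$-th column of the tableau $t$. There is a reduced word for $w_t$ which passes only through paths, each step replacing adjacent letters $(a,b)$ with $a>b$ by $(b,a)$. Let $f$ be a local section of $a_\lambda\cM_k$. We make four claims.

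(a) \emph{$f$ is supported on words with distinct letters in each block.} This is Pieri's rule: a skew representation contains the sign only if its shape is a vertical strip. Such paths have shape $\leq\lambda$, and $t_\lambda$ is the only one of shape $\lambda$.

(b) \emph{$w_tf\in\Fil^t$.} By \eqref{eq:young}, $w_tf$ is supported on words $wt'$ with $t'$ as in (a) and $w\leq w_t$ in the Bruhat order. Fix $j$. Let $b_m$ and $b_m'$ count the first $j$ positions which come from block $m$ under $w_t$ and under $w$. Then $b$ is a partition, and the partial sums of $b'$ are at least those of $b$. So for each $r$, the number of letters $\leq r$ among the first $j$ letters of $wt'$ is at most
\[\sum_m\min(r,b_m')\leq\sum_m\min(r,b_m).\]
The right side is the corresponding number for $t$. Hence $wt'\geq t$.

(c) \emph{$(w_tf)(t)=(\alpha_t/\alpha_{t_\lambda})f(t_\lambda)$.} By \eqref{eq:young}, a step $(a,b)\mapsto(b,a)$ multiplies the leading coefficient by $1+\kappa^{-1}$, with $\kappa$ taken before the step. The same step changes one factor of $\alpha$ from $-\kappa$ to $-\kappa-1$.

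(d) \emph{$f(t_\lambda)$ ranges over $\alpha_{t_\lambda}\cC_{\lambda+\rho}$.} Indeed $f\in\Fil^{t_\lambda}$ by (b), and $(a_\lambda f')(t_\lambda)=f'(t_\lambda)$ for every section $f'$. Now use \eqref{eq:alpha}.

By (b), (c), (d) and \eqref{eq:alpha}, the sheaf $w_ta_\lambda\cM_k$ surjects onto the $t$-th graded piece of $\cM_k$. Proceeding in lexicographic order, we can write any local section as $\sum_tw_tf_t$. Here, for $t$ of shape $\nu$, the section $f_t\in a_\nu\cM_k$ is either zero or nonzero at $t_\nu$. Let $\nu$ be the largest shape which occurs, and let $1_{t_\nu}$ be the indicator function. The component of shape $\nu$ is $\sum_tw_t1_{t_\nu}\otimes f_t(t_\nu)$. It is nonzero, as the $w_t1_{t_\nu}$ are linearly independent.

It follows that $\cM_k^{\leq\lambda}/\cM_k^{<\lambda}=\big(\bigoplus_t\Zp w_t1_{t_\lambda}\big)\otimes\cC_{\lambda+\rho}$. The lattice in parentheses is then $S_k$-stable, so it equals $\Zp S_k\cdot1_{t_\lambda}$. By (R3) it is isomorphic to $S^\lambda$.
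\end{proof}

\subsection{Exactness}

\begin{theorem}\label{thm:M}
There is an exact functor $\cM$ from $\Rep G$ to $L^+G$-equivariant coherent sheaves on $\Sp$ with the following properties.
\begin{enumerate}
\item $\cM(\nabla(\lambda))\cong\cC_{\lambda+\rho}$.
\item If $W$ is $\Zp$-free, then $\cM(W)$ is MCM with dual $\cM(W^\circ)$. If $pW=0$, then $\cM(W)$ is Cohen--Macaulay of dimension $d$, with dual $\cM(W^\circ)$ over $\Fp$.
\item $\cM(W\otimes V^{\otimes j})\cong H^j\cM(W)$, naturally in $W$ and $S_j$-equivariantly.
\end{enumerate}
\end{theorem}
\begin{proof}
By (R2) and Lemma \ref{lem:Sk}, the rule $V^{\otimes k}\mapsto\cM_k$ defines an additive functor on tilting modules. By (R1) it extends termwise to a triangulated functor $\cM$ on $D^b(\mathrm{Pol}_k)$. This functor intertwines derived contravariant duality with $\DD$, by Lemma \ref{lem:Sk}. By Proposition \ref{prop:specht}, $\cM(W)$ has a filtration with graded pieces
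\[\mathrm{RHom}_G(\Delta(\lambda),W)\otimes\cC_{\lambda+\rho}.\]
This gives (1). Dually, $\cM(\Delta(\lambda))=\DD\cC_{\lambda+\rho}$ is a sheaf. By (R1), $\cM(W)$ therefore lies in degrees $\leq0$ for every module $W$. Applying this to $W$ and $W^\circ$, we get (2) from Lemma \ref{lem:CM}. Every module is a successive extension of modules of the two kinds in (2), so $\cM$ is exact. Part (3) holds for tilting modules by construction, and hence for complexes of them.

Finally, $\cM(\det)=\pi_*\omega^n\cG_\rho$ is the translate of $\cC_\rho$ by $N\mapsto xN$. This translation commutes with $H$ and $s$. So tensoring with $\det$ corresponds to this translation, and $\cM$ extends from polynomial representations to $\Rep G$.
\end{proof}

\section{Wach modules and the Emerton--Gee stack}\label{sec:wach}

From now on stacks are classical, and functors are underived unless marked. Let $\cW$ be the stack of pairs $(D,N)$, where $D\in\cX(R)$ is an \'etale $(\varphi,\Gamma)$-module over $R((v))$ and $N\subset D$ is a lattice stable under $\Theta=(1-\gamma)/v$. These are Wach modules. The lattice $\varphi^*N$ spanned by $\varphi(N)$ is a regular $\Theta$-module, since $x$ divides $\varphi(v)/v$. We obtain maps
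\[\cX\xleftarrow{\ q\ }\cW\xrightarrow{\ f\ }[\Sp/L^+G],\qquad f(D,N)=(\varphi^*N,N).\]
Let $\cW_h$ be the locus $x^h\varphi^*N\subset N\subset x^{-h}\varphi^*N$. Modulo $p^a$, the map $\cW_h\to\cX$ is representable and proper. Indeed this holds for the stack of all lattices of bounded height \cite{PR}, \cite[\S3.1]{EG}, and stability is a closed condition.

For generic torsion $W$ we define
\[\fA(W)=q_*f^*\cM(W).\]
For arbitrary generic $W$, we let $\fA(W)$ be the system of the $\fA(W/p^a)$.

\subsection{Straightening}
Work over $\mathbb{Z}/p^a$, and let $m\geq2h$ be a large multiple of $p^{a-1}$. Then $x^m=v^m$ and $\varphi(x^m)=x^{pm}$. Truncate $S$ modulo $x^{pm}$, and restrict $\Sp$ to the lattices between $x^h\Lambda$ and $x^{-h}\Lambda$. Let $\widetilde\cW\to\cW_h$ and $\widetilde\Sp\to\Sp$ be the torsors of bases of $N/x^mN$. Both maps are smooth of relative dimension $n^2m$.

\begin{proposition}\label{prop:straight}
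The map $f$ identifies $\widetilde\cW$ with a closed subscheme of $\widetilde\Sp$ cut out by $\dim S_{\Fp}$ equations.
\end{proposition}
\begin{proof}
Given a basis $\beta$ of $N$, write $\beta=\varphi(\beta)P$ and $\Theta\beta=\beta B'$. The matrix of $\Theta$ on $\varphi^*N$ is $\Phi(B')=v^{-1}\varphi(v)\varphi(B')$. The operators $\varphi$ and $\gamma$ commute exactly when
\[B'=b(\Phi(B'),P),\qquad\text{where }b(B,P)=P^{-1}\big(B\gamma(P)+\delta(P)\big).\]
Continuity of the $\Gamma$-action is automatic, as $\gamma-1$ is topologically nilpotent on $N$.

If $m$ divides $j$, changing $B'$ by a multiple of $x^j$ changes the right side by a multiple of $x^{pj-2h}$, hence of $x^{2j}$. So a solution modulo $x^m$ lifts uniquely to a solution. A change of basis $A\equiv1\bmod x^m$ fixes $B'$ modulo $x^m$, and it replaces $P$ by $P\cdot(P^{-1}\varphi(A)^{-1}P)A$. By the same contraction, $A\mapsto(P^{-1}\varphi(A)^{-1}P)A$ is a bijection of the congruence subgroup. The action is thus free, with the same orbits as right translation.

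Hence $\widetilde\cW$ is the locus of $(B,P)\in\widetilde\Sp$ where $B=\Phi(b(B,P))$ as points of $S$.
\end{proof}

\subsection{Finiteness}

\begin{lemma}\label{lem:finite}
Let $\lambda$ be generic and $\mu=\lambda+\rho$. The preimage in $\cW$ of the support of $\cC_\mu/p^a$ is finite over $\cX$.
\end{lemma}
\begin{proof}
By properness, it suffices to show that a geometric point $D$ contains finitely many of the lattices in question. Let $N$ and $N'$ be two of them, and let $r$ be minimal with $x^rN\subset N'$. Then $pr$ is minimal with $x^{pr}\varphi^*N\subset\varphi^*N'$. By Proposition \ref{prop:C}(2),
\[x^{r+\mu_1}\varphi^*N\subset x^rN\subset N'\subset x^{\mu_n}\varphi^*N'.\]
So $r\leq e=e(\lambda)$, and by symmetry $x^eN\subset N'\subset x^{-e}N$. On $x^{-e}N/x^eN$ the linear operator $\Theta$ has eigenvalues $\mu_i+j$ with $-e\leq j<e$. They are distinct because $\lambda$ is generic, so there are finitely many stable subspaces.
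\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{sec:proofA}
\emph{Exactness and part (1).} Let $W$ be generic and torsion. Since $\cM(L(\lambda))\subset\cC_{\lambda+\rho}/p$, Lemma \ref{lem:finite} shows that the support of $f^*\cM(W)$ is finite over $\cX$. Its dimension is therefore at most $\dim\cX_{\mathrm{red}}=d_0$ \cite[Theorem 6.5.1]{EG}.

On $\widetilde\Sp$ the sheaf $\cM(W)$ is Cohen--Macaulay of dimension $\dim S_{\Fp}+d_0+n^2m$. The equations of Proposition \ref{prop:straight} cut its support down to dimension at most $d_0+n^2m$, so they form a regular sequence on it. Hence $f^*\cM(W)$ is Cohen--Macaulay of dimension $d_0$, and it is exact in $W$. Finite pushforward preserves both properties. Exactness for arbitrary generic $W$ follows from the Artin--Rees lemma.

By Proposition \ref{prop:C}(2), the other composition factors of $\nabla(\lambda)/p$ are supported in types $<\lambda+\rho$. So $\cM(L(\lambda))$ has rank one on $\Sp_{\lambda+\rho}$. The Wach module of a suitable sum of powers of the cyclotomic character has this type. Hence $\fA(L(\lambda))\neq0$, and $\fA$ is faithful.

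\emph{Part (2).} Cohen--Macaulay duality commutes with finite pushforward. Locally it also commutes with smooth pullback and with quotients by regular sequences. Theorem \ref{thm:M}(2) thus gives the required isomorphism at each point of $\cW$ above $\bar r$, after a faithfully flat local extension. Isomorphism classes of finite modules descend along such extensions \cite[Proposition 2.5.8]{EGA}.

\emph{Part (3).} Put $\mu=\lambda+\rho$ and $M=M_{\bar r}(W)$. By exactness and (1), $M$ is $\Zp$-flat and, if nonzero, Cohen--Macaulay of dimension $n^2+d_0+1$. This is the dimension of $R^\mu_{\bar r}$ when that ring is nonzero \cite{Kis}.

The scheme-theoretic support of $\cM(W)$ is the flat closure of the component of type $\mu$. By Lemma \ref{lem:finite}, its preimage in $\cW\times_\cX\Spf R_{\bar r}$ is $\Spf R'$ for a finite $R_{\bar r}$-algebra $R'$. As $\cM(W)[1/p]$ is a line bundle, Fitting ideals show that $M[1/p]$ is invertible over $R'[1/p]$. It remains to prove that $R'[1/p]=R^\mu_{\bar r}[1/p]$. We compare points with values in a finite local $\Qp$-algebra $A$.

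We use Berger's theorem \cite[\S III.4]{Ber}. A $p$-adic representation is crystalline if and only if its $(\varphi,\Gamma)$-module contains a Wach module over $\Zp[[u]][1/p]$. This module is unique and exact in the representation, and its type gives the Hodge--Tate weights. Its intersection with the $(\varphi,\Gamma)$-module of a lattice is an integral Wach module. Taking Teichm\"uller invariants replaces $\Zp[[u]]$ by $\fS$.

A map $R'\to A$ factors through an order in $A$. It gives a Wach module of type $\mu$, and so a point of $R^\mu_{\bar r}$. By uniqueness, this point determines the map.

Conversely, take a map $R^\mu_{\bar r}\to A$. By exactness its Wach module is $A$-flat, hence free over $\fS\otimes A$. Choose a basis lifting a basis of the integral Wach module over the residue field of $A$. Consider the matrices of $\Theta$ and of $x^hP^{\pm1}$, and those comparing this basis with a basis of $D$. They have bounded coefficients and are integral modulo the nilpotent maximal ideal. So they are defined over some order in $A$, and we get a point of $R'$. \qed

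\section{Frobenius twists and the Breuil--M\'ezard identities}\label{sec:frob}

In this section we work over $\Fp$. Let $U=\bigwedge^aV$, with highest weight $\varpi_a$.

\subsection{An analogue of $p$-curvature}
Let $\Lambda$ be a regular $\Theta$-module and $\bar\Lambda=\Lambda/x\Lambda$. The operator $\Theta$ acts on $x^j\Lambda/x^{j+1}\Lambda$ by $j$. So its generalized kernel on $\Lambda/x^{p+1}\Lambda$ is an extension of $\bar\Lambda$ by $x^p\bar\Lambda$. On it $\Theta$ acts as $x^p\Psi$ for some $\Psi\in\mathrm{End}(\bar\Lambda)$.

Given a $\Psi$-stable subspace of codimension $a$ in $\bar\Lambda$, let $\Lambda'$ be generated by $x^p\Lambda$ and by the lift of the subspace to the kernel of $\Theta$ on $\Lambda/x^p\Lambda$. Then $\Lambda'$ is a regular $\Theta$-module of type $p\varpi_a$. Let $S_a\to S$ be the space of these subspaces.

The matrix $\Psi$ is the coefficient of $x^p$ in $B$ plus a polynomial in the lower coefficients. So $S_a$ is the product of a partial Grothendieck--Springer space with an affine space. It is smooth with trivial canonical bundle, and it is finite \'etale over the locus $S^{\mathrm{rs}}$ where $\Psi$ has distinct eigenvalues.

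\begin{lemma}\label{lem:psi}
If $\Lambda=\varphi^*N$, then $\Psi$ is the operator $\Theta$ on $N/xN$. The lattices $\Lambda'$ are the $\varphi^*N'$, where $xN\subset N'\subset N$ is stable of colength $a$.
\end{lemma}
\begin{proof}
Let $\Theta\beta=\beta B'$ and $B_0=B'\bmod x$. Then $\Theta\varphi(\beta)\equiv\varphi(\beta)x^{p-1}B_0\bmod x^{p+1}$. Put $\tilde\beta=\varphi(\beta)(1+x^{p-1}B_0)$. Lemma \ref{lem:delta} gives $\Theta\tilde\beta\equiv\tilde\beta x^pB_0\bmod x^{p+1}$. Both claims follow.
\end{proof}

\subsection{The sheaf of a Frobenius twist}
Let $\mathrm{pr}:S_a\times_S\Sp\to\Sp$ be the projection. Let $g:S_a\times_S\Sp\to[\Sp/L^+G]$ send $(\Lambda,\Lambda',N)$ to $(\Lambda',N)$.

\begin{proposition}\label{prop:twist}
Over $S^{\mathrm{rs}}$ we have $\cM(U^{(1)}\otimes W)\cong\mathrm{pr}_*g^*\cM(W)$, naturally in $W$.
\end{proposition}
\begin{proof}
We first compute $\cF=\cM(U^{(1)})=\cM(L(p\varpi_a))$ over all of $S$. Put $\mu=\rho+p\varpi_a$.

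\emph{Step 1: the support.} By Theorem \ref{thm:M} and Proposition \ref{prop:C}(2), the support of $\cF$ is a union of closures of strata $\Sp_\nu$. Here $\nu\leq\mu$ is strictly decreasing, and it is a permutation of $\rho$ modulo $p$. The eigenvalues $0,\dots,n-1$ are distinct, so $H\cF=\bigoplus_jRf_{j*}\cF$, where $f_j(N)$ is the stable sublattice whose quotient has eigenvalue $j$. By Steinberg's tensor product theorem, $H\cF=\cM(L(\epsilon_1+p\varpi_a))$. On the support of this sheaf the eigenvalues are $\rho+\epsilon_1$. Hence $Rf_{j*}\cF=0$ for $j\leq n-2$.

Suppose that $\Sp_\nu$ occurs, with $\nu_i\equiv j$ and $\nu_{i'}\equiv j+1$ for some $i<i'$. By the triangular form in Section \ref{sec:special}, $N'=f_j(N)$ has the strictly decreasing type $\nu+\epsilon_i$. Moreover $xN/xN'$ is the unique eigenline of eigenvalue $j+1$ in the $i$-th step of the canonical flag of $N'/xN'$. So $f_j$ is injective on $\Sp_\nu$. As $\mathrm{supp}\,\cF$ has dimension $d$, it is finite over the generic point of $f_j(\Sp_\nu)$. Then $Rf_{j*}\cF\neq0$, a contradiction.

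Therefore $\nu=\rho+p\nu'$ with $\nu'\leq\varpi_a$ dominant, which forces $\nu=\mu$. As in Section \ref{sec:proofA}, $\cF$ has rank one on $\Sp_\mu$.

\emph{Step 2: the sheaf.} Let $Z\to S_a$ be the flag bundle of $\Lambda'/x\Lambda'$. The tower for $\rho$, started at $\Lambda'$, maps $Z$ to $\Sp$. Each step of that tower is invertible, and the eigenvalues of $N$ determine its chain. So this proper map is a monomorphism, hence a closed immersion. Its image is irreducible of dimension $d$ and lies in types $\leq\mu$. It meets $\Sp_\mu$ at $\Theta=\delta$. Hence $Z$ is the closure of $\Sp_\mu$.

Thus $\cF$ is a Cohen--Macaulay sheaf of rank one on the smooth variety $Z$, that is, a line bundle. It is self-dual, so $\cF^{\otimes2}\cong K_Z\cong\cO(-2\rho)$. Since $\mathrm{Pic}\,Z$ is torsion-free, $\cF\cong\cO(-\rho)$. Units on $Z$ are constant, so the two equivariant structures differ by a power of $\det\bar\Lambda$. Scalar matrices act on both with weight $d_0$, so they agree.

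\emph{Step 3: tensoring.} We have shown that $\cF\cong R\mathrm{pr}_*Lg^*\cM(\Fp)$. The functor $H$ and the endomorphism $s$ commute with $R\mathrm{pr}_*Lg^*$. By Theorem \ref{thm:M}(3), we get $\cM(U^{(1)}\otimes W)\cong R\mathrm{pr}_*Lg^*\cM(W)$ naturally for tilting $W$. Over $S^{\mathrm{rs}}$ the map $\mathrm{pr}$ is finite, so $Lg^*\cM(W)$ is a sheaf there. The isomorphism then extends termwise to complexes of tilting modules, and hence to all $W$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
(1) Let $\cW'$ be the stack of triples $(D,N,N')$, where $xN\subset N'\subset N$ are stable lattices and $N'$ has colength $a$. Let $\mathcal N$ be the pullback of $\cM(W)$ to $\cW'$ along $(\varphi^*N',N)$. We show that both sides of the isomorphism are the direct image of $\mathcal N$ on $\cX$.

On the support of $f^*\cM(U^{(1)}\otimes W)$, the operator $\Theta$ has distinct eigenvalues on $N/xN$. By Lemma \ref{lem:psi} this support lies over $S^{\mathrm{rs}}$. Proposition \ref{prop:twist} and Lemma \ref{lem:psi} then identify $f^*\cM(U^{(1)}\otimes W)$ with the direct image of $\mathcal N$ under $(D,N,N')\mapsto(D,N)$.

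Since $W$ is $n$-deep, the $a$ steps of $H^a\cM(W)$ are \'etale. So this sheaf is a sum over words of length $a$ in the $n$ eigenvalues. The group $S_a$ acts by \eqref{eq:young}, where $\kappa$ and $\kappa\pm1$ are units whenever the two letters differ. A sign-isotypic section vanishes on words with two equal adjacent letters, hence on all words with a repeated letter. The orderings of a set of $a$ distinct letters span a regular representation, whose sign part is identified with one summand by evaluation at a fixed ordering.

By Theorem \ref{thm:M}(3), $\cM(W\otimes U)$ is therefore obtained from $\cM(W)$ by the correspondence $xN\subset N'\subset N$ of colength $a$. On the support, both of its projections are finite. Pulling back along $f$, we find that $f^*\cM(W\otimes U)$ is the direct image of $\mathcal N$ under $(D,N,N')\mapsto(D,N')$. This proves (1).

(2) Put $e=e(\lambda)$. By Theorem \ref{thmA}(3), $Z(\cX^{\lambda+\rho}_{\Fp})$ is the cycle of $\fA(\nabla(\lambda)/p)$, and cycles are additive. A composition factor of $\nabla(\lambda)/p$ has the form $L(\lambda^0)\otimes L(\lambda^1)^{(1)}$. Here $\lambda^0$ is $p$-restricted and $(3e+n)$-deep, and $\lambda^1_1-\lambda^1_n\leq e$. The class of $L(\lambda^1)$ is an integral combination of products of a power of $\det$ with at most $\lambda^1_1-\lambda^1_n$ fundamental representations.

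Remove the Frobenius twists from these factors one at a time. Each fundamental factor lowers the depth by at most one, and the invariant $e(\cdot)$ of every composition factor stays $\leq e$. So all modules which occur are $(2e+n)$-deep and generic. By (1) no step changes the cycle, and no step changes the restriction to $\GL_n(\Fp)$.

We end with products of $L(\lambda^0)$ and untwisted factors. By the translation principle \cite[Chapter II.7]{Jan}, their composition factors have highest weights in the alcove of $\lambda^0$. These weights are $p$-restricted and generic. Finally, two choices of $\lambda_\sigma$ differ by a power of $\det^{p-1}$, so $Z_\sigma$ is well defined by the case $a=n$ of (1). \qed

\section{Examples}

\subsection{The lowest alcove}
Let $\mu=\lambda+\rho$ with $\mu_1-\mu_n\leq p$. Every step of the tower is then invertible, so $\cM(\nabla(\lambda))$ is the direct image of $\cO(-\rho)$ from $S\times\cB$. In the Fontaine--Laffaille range, $\fA(\nabla(\lambda))$ is thus the line bundle $\cO(-\rho)$ attached to the Hodge filtration.

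\subsection{The second alcove for $\GL_2$}
Let $n=2$ and $\mu=(p+b,0)$ with $2\leq b\leq p-3$. The weight $\lambda=\mu-\rho$ is generic, and $\nabla(\lambda)=\mathrm{Sym}^{p+b-1}V$. Exactly one step of the tower exchanges eigenvalues differing by $p$. The tower is therefore smooth over $\{zz'=p\}$, where $z=0$ is the boundary of that step. The sequence
\[0\to L(p+b-1,0)\to\mathrm{Sym}^{p+b-1}V/p\to L(p-1,b)\to0\]
goes under $\cM$ to the direct image of a sequence which is locally
\[0\to z\cO/(zz')\to\cO/(zz')\to\cO/(z)\to0 .\]

\appendix
\section{Logarithmic vanishing for Frobenius split pairs}

We need a relative logarithmic form of Petrov's vanishing theorem. For related results on projective pairs, see \cite{IY}.

\begin{lemma}\label{lem:nakano}
Let $X$ be a smooth variety of dimension $\ell$ over $\Fp$, let $\partial$ be a simple normal crossings divisor, and let $\tau:X\to Y$ be projective. Assume that $X$ has a Frobenius splitting given by a section of $K_X(\partial)^{1-p}$. Let $A$ be a $\tau$-ample divisor with support $\partial$, whose coefficients are all positive (put $\eta=0$) or all negative (put $\eta=1$). Then
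\[R^i\tau_*\,\Omega_X^a(\log\partial)(-\eta\partial)=0\qquad\text{for }a+i>\ell .\]
\end{lemma}
\begin{proof}
We may take $Y$ affine. Choose $m$ prime to $p$ and larger than the absolute values of the coefficients of $A$. Let $X'$ be the stack of $m$-th roots of the components of $\partial$. It is a smooth tame Deligne--Mumford stack, and it carries the line bundle $L=\cO(A/m)$. No coefficient of $A/m$ is an integer. Taking invariants in local coordinates therefore shows that $\Omega^a_{X'}\otimes L$ pushes forward to
\[\Omega_X^a(\log\partial)(\lfloor A/m\rfloor)=\Omega^a_X(\log\partial)(-\eta\partial).\]

The log canonical bundle of $X$ pulls back to that of $X'$. So the given section defines a map $F_*\cO_{X'}\to\cO_{X'}$. It is a splitting, because it is one on a dense open substack.

By \cite[Theorem 1.2]{Pet}, extended to smooth stacks in \cite[\S5]{Pet}, the complex $F^*F_*\Omega^\bullet_{X'}$ is the sum of its shifted cohomology sheaves. (Petrov attributes this statement for varieties to Bhatt and to Vologodsky.) The splitting makes $F_*\Omega^\bullet_{X'}$ a retract of $F_*F^*F_*\Omega^\bullet_{X'}$, so it decomposes too. Hence
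\[\bigoplus_{a+i=j}H^i(X',\Omega^a\otimes L)\cong H^j(X',\Omega^\bullet\otimes L^p).\]
The right side vanishes if $H^i(X',\Omega^a\otimes L^p)=0$ whenever $a+i=j$. By iteration we may replace $L$ by $L^{p^r}$ with $r\gg0$. For $j>\ell$ only the degrees $i>0$ occur, and these groups are zero by Serre vanishing on $X$.
\end{proof}

\end{document}
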